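\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bU}{\overline{U}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The constant in Bombieri's inequality]{The exact asymptotic constant in Bombieri's inequality for linear factors and the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_N$ be the best constant in the inequality
$\prod\|z-z_i\|\le K_N\sqrt{e^N/(N+1)}\,\|\prod(z-z_i)\|$ for the Bombieri--Weyl norm.
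We prove that $K_N$ converges to $3^{1/4}\Gamma(1/3)^{3/2}/(2\pi)=0.918427\ldots$, which answers a question of Etayo.
The main step is a crystallization theorem: on every flat torus, and for every number of zeros, the geometric mean of a theta function is at most this constant times its quadratic mean, with equality only if the zeros form a triangular lattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Inequalities of polynomials}

The Bombieri--Weyl norm of a polynomial $P(z)=\sum_{i=0}^Na_iz^i$ of degree $N$ is given by $\|P\|^2=\sum\binom Ni^{-1}|a_i|^2$. Let $K_N$ be the smallest number such that
\begin{equation}\label{eq:KN}
\prod_{i=1}^N\|z-z_i\|\le K_N\sqrt{\frac{e^N}{N+1}}\;\Big\|\prod_{i=1}^N(z-z_i)\Big\|
\qquad\text{for all }z_1,\dots,z_N\in\C .
\end{equation}
Iterating Bombieri's inequality \cite{BBEM} gives the factor $\sqrt{N!}$ on the right. Etayo found the true order of growth, using the well conditioned polynomials of \cite{BEMO} for the lower bound.

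\begin{thm}[\cite{E}]
We have $K_N\le1$ and $\liminf K_N>0$.
\end{thm}

She also posed the following problem, motivated by Beltr\'an's observation \cite{B} that the extremal configurations in \eqref{eq:KN} seem to resemble those in Smale's 7th problem.

\begin{prob}[\cite{E}*{}]\label{prob}
Does $K_N$ converge as $N\to\infty$?
\end{prob}

\subsection{A crystallization problem}

Write $\av{\,\cdot\,}$ for the mean over a compact surface. On the Riemann sphere put $|\psi|=|P(z)|(1+|z|^2)^{-N/2}$, with $P=\prod(z-z_i)$. Then $\|P\|^2=(N+1)\av{|\psi|^2}$ and $\av{\log|\psi|}=\sum\log\|z-z_i\|-N/2$, so that
\begin{equation}\label{eq:GM}
K_N=\sup_P\frac{\exp\av{\log|\psi|}}{\av{|\psi|^2}^{1/2}} .
\end{equation}
Hence \eqref{eq:KN} asks for the minimum of an exponential integral of the potential of $N$ point charges. Such integrals are studied on compact Riemann surfaces in \cite{EHO,HX}, following Hedenmalm's work on geometric zero packing \cite{H}.

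For two related problems the triangular lattice has recently been shown to be optimal. The first is the logarithmic energy \cite{O1,O2,MS}, which is a sum over pairs of points. The second is Abrikosov's quotient $\av{|\psi|^4}/\av{|\psi|^2}^2$, which reduces to the Fourier bounds of \cite{O2}; see \cite{DS,C}. The quotient \eqref{eq:GM} is not a pair energy, and we know of no such reduction for it. To our knowledge its optimal asymptotic value has not been determined before.

\subsection{Notation}

Let $\Lambda=\ell(\mathbb Z+e^{i\pi/3}\mathbb Z)$, $\ell^2=2\pi/\sqrt3$, be the triangular lattice of covolume $\pi$. We put
\[
K_\infty=3^{1/8}|\eta(e^{i\pi/3})|=\frac{3^{1/4}\,\Gamma(1/3)^{3/2}}{2\pi}=0.918427\ldots,
\]
where $\eta(\cdot)$ is Dedekind's function, and
\[
\Phi(t)=e^{2t}-2t,\qquad Z=1-2\log K_\infty,\qquad\theta_0=\pi/6 .
\]
A function $f(s)$ of a positive variable is also regarded as a function on the plane, with $s$ the squared distance to the relevant center. Throughout, $x$ stands for $S-1$.

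\subsection{Main results}

Our first result solves Problem \ref{prob} and identifies the limit.

\begin{thm}\label{thm1}
We have $\displaystyle\lim_{N\to\infty}K_N=K_\infty$.
\end{thm}

We deduce it from an inequality that holds with no error term.

\begin{thm}\label{thm2}
Let $\mathbb T$ be a flat torus of area $\pi N$, let $z_1,\dots,z_N\in\mathbb T$, and let $u$ solve
\begin{equation}\label{eq:pde}
\Delta u=2\pi\sum_{i=1}^N\delta_{z_i}-2 .
\end{equation}
Then $e^{\av u}\le K_\infty\av{e^{2u}}^{1/2}$. Equality holds if and only if the points are distinct and lift to a congruent copy of $\Lambda$.
\end{thm}

The solutions of \eqref{eq:pde} are the functions $\log(|f|e^{-|z|^2/2})$ with $f$ a theta function. Adding a constant to $u$ shows that the inequality in Theorem \ref{thm2} is equivalent to
\begin{equation}\label{eq:goal}
\int_{\mathbb T}(\Phi(u)-Z)\ge0\qquad\text{for every solution of \eqref{eq:pde}.}
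\end{equation}

The Gram matrix of $N$ linear forms has permanent $N!$ times the squared norm of their product. So Theorem \ref{thm1} can also be read as follows.

\begin{cor}
The least permanent of an $N\times N$ positive semidefinite complex matrix of rank at most two with unit diagonal is $(K_\infty^{-2}+o(1))(N+1)!\,e^{-N}$.
\end{cor}

The geometric frame of our proof is the one used for the logarithmic energy in \cite{O1,MS}. Voronoi cells are cut into right triangles, a comparison function is defined ray by ray, and the local estimates are added by means of Euler's formula, as in Fejes T\'oth \cite{FT}. We use no result of those papers. Two new ideas are needed. First, we test \eqref{eq:pde} against a function that contains a truncation of $u$ itself. This bounds the exponential integral from below by a first order expression, even when zeros cluster. Second, we let the comparison function depend affinely on the squared legs of the triangle, which turns the local estimate into a convexity statement.

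The proof does not rely on computer-assisted verification. Its numerical inputs are rapidly convergent series, integrals of polynomials and inequalities between explicit functions of one variable.

\subsection{Organization}

Section \ref{sec2} bounds \eqref{eq:goal} from below by integrals along rays. Section \ref{sec3} constructs the comparison function. Theorems \ref{thm2} and \ref{thm1} are proved in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6} lists some open problems, and Section \ref{sec7} contains the numerical estimates.

\section{A lower bound along rays}\label{sec2}

\subsection{A radial model}

Let $c=(1-1.81e^{-0.9})^{-1}$ and
\begin{gather*}
U(s)=\tfrac12\log(cse^{-s}),\qquad \bU(s)=U(\min(s,0.9)),\qquad \chi=\bU-U,\qquad \varrho=e^{2\bU},\\
\gamma=\varrho(1)-1,\qquad m(s)=\int_0^s(\varrho-1),\qquad n(s)=m(s)-\gamma(s-1).
\end{gather*}
The choice of $c$ gives $m(1)=0$. Therefore $m\le0$ on $[0,1]$, $n\ge0$, and $n=0$ on $[0.9,\infty)$. Define $\nu$ by $\nu'=m/(2s)$ and $\nu(0.9)=-\gamma U(0.9)$, and put $\bar\nu(s)=\nu(\min(s,0.9))=\nu-\gamma\chi$. On $[0,0.9]$,
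\[
\nu(s)=\nu(0)-\frac s2+cI(s),\qquad I(s)=\sum_{k\ge0}\frac{(-1)^ks^{k+2}}{2\,k!\,(k+2)^2}.
\]
Numerically,
\begin{gather*}
c=3.786317,\qquad\gamma=0.385461,\qquad U(0.9)=0.163017,\\
\nu(0)=0.124755,\qquad Z=1.170186 .
\end{gather*}

\subsection{A truncated Green identity}

Let $u$ solve \eqref{eq:pde}. Passing to a finite cover, we may assume that all periods are longer than $1/5$. Let $\mathcal P$ be a maximal $1/5$-separated subset of $\{z_i\}$, and let $s$ be the squared distance to $\mathcal P$. In each Voronoi cell of $\mathcal P$ we use coordinates $(s,\theta)$, where $\theta$ is the polar angle. The area element is $\frac12ds\,d\theta$, and the boundary of the cell is a curve $s=S(\theta)$.

Let $G$ be a Lipschitz function on $\mathbb T$ with $G\le0.043$. Put
\begin{equation}\label{eq:F}
F=\max\big(u-\bU,\,2G-\tfrac14\big),\qquad \hat u=\bU+F,\qquad \Xi=\bar\nu+\gamma(F-2G).
\end{equation}
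Both $F$ and $\Xi$ are Lipschitz. On each ray of each cell define $\cL=\cL(\theta)$ by
\begin{equation}\label{eq:L}
\gamma\cL=\frac12\int_0^S\big(\Phi(\hat u)-Z+\nabla\hat u\cdot\nabla\Xi-2\Xi\big)\,ds+\Xi|_{s=0}.
\end{equation}

\begin{lem}\label{lem:green}
We have $\int_{\mathbb T}(\Phi(u)-Z)\ge\gamma\sum_{\rm cells}\int_0^{2\pi}\cL\,d\theta$. The inequality is strict if $\mathcal P$ has fewer than $N$ points.
\end{lem}

\begin{proof}
By \eqref{eq:pde}, $\int(\nabla u\cdot\nabla\Xi-2\Xi)+2\pi\sum_i\Xi(z_i)=0$. Add this identity to $\int(\Phi(u)-Z)$. At a zero that was discarded in forming $\mathcal P$ (counting multiplicities) we have $s<0.04$ and $F=2G-\frac14$. There $\Xi\ge\nu(0)-0.02-\gamma/4>0$, so these terms can be dropped.

It remains to replace $u$ by $\hat u$. Let $v=\hat u-u\ge0$. On $\{v>0\}$ we have $\Xi=\bar\nu-\gamma/4$ and $\hat u\le\bU-U(0.9)$, so that $e^{2\hat u}\le\min(\varrho,1)$. Thus $\nabla v\cdot\nabla\Xi=\nabla v\cdot\nabla\bar\nu$ almost everywhere. Integrating by parts along the rays and using $m\le0$,
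\[
-\int\nabla v\cdot\nabla\bar\nu\ge2\int_{\{s<0.9\}}(\varrho-1)v .
\]
By convexity, $\Phi(u)-\Phi(\hat u)\ge2(1-e^{2\hat u})v$. The two contributions have a nonnegative sum.
\end{proof}

Let $\beta(t)=e^{2t}-1-2t\ge0$ and
\[
R(S)=\frac1\gamma\Big(\frac12\int_0^S(\Phi(\bU)-Z)\,ds-x\bar\nu(S)\Big)-2x\chi(S)+\frac12\int_0^S|\nabla\chi|^2ds .
\]

\begin{lem}\label{lem:ray}
Let $F,G$ be any Lipschitz functions, let $\hat u,\Xi$ be as in \eqref{eq:F}, and put $g=G+\chi$. Then
\[
\cL=R(S)+2x\,g(S)+\frac{n(S)}\gamma F(S)+\frac12\int_0^S\Big(\frac{\varrho\beta(F)}\gamma+|\nabla(F-G)|^2-|\nabla g|^2\Big)ds .
\]
\end{lem}

\begin{proof}
For a Lipschitz function $\zeta$, integration by parts along the ray gives
\begin{gather*}
\mathcal G(\zeta):=\frac12\int_0^S(\nabla\bU\cdot\nabla\zeta-2\zeta)\,ds+\zeta(0)=-x\zeta(S)+\frac12\int_0^S\nabla\chi\cdot\nabla\zeta\,ds,\\
\frac12\int_0^S\big(\Phi'(\bU)\zeta+\nabla\bar\nu\cdot\nabla\zeta\big)ds+\gamma\mathcal G(\zeta)=n(S)\zeta(S).
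\end{gather*}
In \eqref{eq:L} write $\Phi(\hat u)=\Phi(\bU)+\Phi'(\bU)F+\varrho\beta(F)$ and $\nabla F\cdot\nabla(F-2G)=|\nabla(F-G)|^2-|\nabla G|^2$. Apply the second identity to $F$ and the first one to $\bar\nu$ and to $G=g-\chi$.
\end{proof}

The function $R$ is $C^1$ for $S>0$. For $S\ge0.9$ it coincides with
\begin{gather*}
R_0(S)=k_0+k_1x+j(S),\qquad k_0=-0.001401,\quad k_1=0.024708,\\
j(S)=S\log S-\tfrac34S^2-\tfrac12\log S+S-\tfrac14\ \ge\ -x^3/3 .
\end{gather*}

\section{The comparison function}\label{sec3}

\subsection{The triangular lattice}

Let $\sigma$ be the Weierstrass function of $\Lambda$, and let $\rho^\circ=e^{2u^\circ}=c^\circ|\sigma|^2e^{-|z|^2}$, where $c^\circ$ is chosen so that $\av{\rho^\circ}=1$. The classical formulas for the means of $|\vartheta_1|^2$ and $\log|\vartheta_1|$ give $\av{u^\circ}=\log K_\infty$, that is, $\av{\Phi(u^\circ)}=Z$. Let $\varphi$ be the periodic function with $\Delta\varphi=\Phi'(u^\circ)$ and $\av\varphi=0$.

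Put $A_0=\ell^2/4=0.906900$, $B_0=A_0/3$ and $S_c=A_0+B_0$. Let $\triangle(A,B)$ be the triangle with vertices $0$, $\sqrt A$ and $\sqrt A+i\sqrt B$. We call its vertical leg the far side. The Voronoi cell of $\Lambda$ consists of twelve copies of $\triangle(A_0,B_0)$. By symmetry, $u^\circ$ and $\varphi$ have zero normal derivative on the three sides of this triangle. Define on it
\[
F^\circ=u^\circ-\bU,\qquad f^\circ=u^\circ-U,\qquad g^\circ=\frac12\Big(f^\circ+\frac{\nu-\varphi}\gamma\Big),\qquad e^\circ=f^\circ-g^\circ .
\]
With $F=F^\circ$ and $g=g^\circ$ we get $\hat u=u^\circ$ and $\Xi=\varphi$. Let $\mu$ be the corresponding value of $\cL$ on the hypotenuse. We show in Lemma \ref{lem:mu} that
\begin{equation}\label{eq:mu}
0.0066\le\mu\le0.0088 .
\end{equation}
On the far side $s>0.9$, so $\nu=-\gamma U$ near it and $e^\circ=\frac12(u^\circ+\varphi/\gamma)$. Hence
\begin{equation}\label{eq:e}
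\gamma\Delta e^\circ=D:=\rho^\circ-\varrho\quad\text{in }\triangle(A_0,B_0),\qquad\partial_ne^\circ=0\quad\text{on its boundary.}
\end{equation}

\subsection{Affine coordinates}

On $\triangle(A,B)$ write $z=\sqrt A\,X+i\sqrt B\,Y$ with $0\le Y\le X\le1$, and put $\xi=X$, $\eta=Y/X$, $w=\eta^2$. Then
\[
S=A+Bw,\qquad s=S\xi^2,\qquad d\theta=\sqrt{AB}\,\frac{d\eta}S,\qquad \sqrt{A_0B_0}=\theta_0 .
\]
Let $\|\cdot\|_2$ be the $L^2$ norm for the measure $dX\,dY=\xi\,d\xi\,d\eta$ on $\{0\le Y\le X\le1\}$. Using these coordinates on $\triangle(A_0,B_0)$, we regard $f^\circ,g^\circ,e^\circ$ and $D$ as functions of $(X,Y)$. Define
\begin{gather*}
H(X,Y)=\frac{g^\circ(X,Y)-g^\circ(X,0)}{B_0},\qquad q(\xi)=H(\xi,\xi),\\
p(\xi)=g^\circ(\xi,0)+(1-A_0)q(\xi),\qquad T(\xi)=q'(\xi)-\frac{g^\circ_X(\xi,0)}{A_0},\\
b(\eta)=H(1,\eta)-q(1)w .
\end{gather*}
From the series in Section \ref{sec7}, $p(1)=-0.014185$ and $q(1)=0.184947$.

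\subsection{Definition of $g$}

For a ray of squared length $S$ we define the \emph{standard profile} $g_S(r)$, $0\le r\le\sqrt S$, as follows.
\begin{itemize}
\item If $\frac34\le S\le\frac54$, then $g_S(r)=p(\xi)+xq(\xi)$ with $\xi=r/\sqrt S$.
\item If $S<\frac34$, then $g_S(r)=g_{3/4}(r)$.
\item If $S>\frac54$, then $g_S(r)=g_{5/4}(r)$ for $r^2\le\frac54$, and $g_S-\chi$ is constant for $r^2\ge\frac54$.
\end{itemize}

Consider an edge of a cell, at distance $\sqrt A$ from the center. Since $\mathcal P$ is separated, $A\ge0.01$. Along the edge $S=A(1+y^2)$, where $y\ge0$ is the tangent of the angle between the ray and the perpendicular. If the foot of the perpendicular lies in the interior of the edge, it divides the edge into two \emph{half-edges}. Otherwise we speak of a \emph{whole edge}.

For a half-edge with $\frac34\le A<\frac54$, the rays with $S\le\frac54$ fill a copy of a triangle $\triangle(A,B)$ with $A+B\le\frac54$. On that triangle we set
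\begin{equation}\label{eq:g}
g=p(X)+(A-1)q(X)+B\,H(X,Y).
\end{equation}
On all other rays we set $g=g_S$.

Formula \eqref{eq:g} agrees with the standard profile on the two sides through the center, and it gives $g^\circ$ when $(A,B)=(A_0,B_0)$. The two sides of a Voronoi edge are mirror images of each other. Hence $G=g-\chi$ is Lipschitz on $\mathbb T$. By Lemma \ref{lem:norms}, $G\le0.043$, so Lemma \ref{lem:green} applies.

On a ray with the standard profile, Lemma \ref{lem:ray} and $F\ge2G-\frac14$ give
\begin{equation}\label{eq:VW}
\cL\ge V(S)-W(S)y^2,
\end{equation}
where
\[
V(S)=R(S)+2x\,g_S(\sqrt S)+\frac{n(S)}\gamma\Big(2g_S(\sqrt S)-\frac14\Big)-\int_0^{\sqrt S}g_S'(r)^2\,r\,dr .
\]
The term $Wy^2$ comes from the angular derivative of $g$. Since $|dS/d\theta|=2Sy$, we have $W(S)=\|2Sq/\xi-p'-xq'\|_2^2$ on $[\frac34,\frac54]$, and $W=0$ elsewhere.

\section{Proof of Theorem \ref{thm2}}\label{sec4}

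\subsection{Right triangles}

\begin{prop}\label{prop:tri}
Let $A\ge\frac34$, $B>0$, $A+B\le\frac54$ and $\Theta=\arctan\sqrt{B/A}$. If $g$ is given by \eqref{eq:g} on $\triangle(A,B)$, then
\[
\int_0^\Theta(\cL-\mu)\,d\theta\ge-\theta_0\mu,
\]
and equality is possible only for $(A,B)=(A_0,B_0)$.
\end{prop}

\begin{proof}
\emph{Step 1: elimination of $F$.} On the far side,
$g=p(1)+q(1)x+Bb(\eta)\ge-\frac1{16}$, because $b\ge-0.0005$ by Lemma \ref{lem:norms}. Thus $F\ge-\frac38$ there whenever $S\le0.9$, and Lemma \ref{lem:V}(a) gives
\[
R+\frac n\gamma F\ge R_0-0.13\,(0.9-S)_+^2 .
\]
Let $h(t)=(1+t)\log(1+t)-t$ and $e=F-G$. We use the two tangent inequalities
\begin{align*}
\varrho\beta(F)&\ge2DF-\varrho\,h(D/\varrho),\\
\frac{e_X^2}A+\frac{e_Y^2}B&\ge\frac{2e_Xe^\circ_X}{A_0}+\frac{2e_Ye_Y^\circ}{B_0}-A\Big(\frac{e_X^\circ}{A_0}\Big)^2-B\Big(\frac{e_Y^\circ}{B_0}\Big)^2 ,
\end{align*}
where $\varrho=\varrho(S\xi^2)$ and $D=D(X,Y)$. By \eqref{eq:e}, the first two terms on the right of the second line have integral $-\frac2\gamma\iint De$. So $F$ cancels, and the term $\frac2\gamma\iint D(g-\chi)$ remains. Both $\iint Dg$ and $\|g_Y\|_2^2/B=B\|H_Y\|_2^2$ are affine in $(A,B)$. Lemma \ref{lem:ray} therefore gives
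\begin{equation}\label{eq:Psi}
\frac1{\sqrt{AB}}\Big(\int_0^\Theta(\cL-\mu)\,d\theta+\theta_0\mu\Big)\ge\Psi(A,B)-0.13\int_0^1\frac{(0.9-S)_+^2}S\,d\eta .
\end{equation}
Here $\Psi$ does not depend on $F$, and
\begin{align*}
\Psi&=\int_0^1\Pi_\eta(S)\,d\eta-2\int_0^1\frac{Bb}S\,d\eta-\frac{\|g_X\|_2^2}A+\frac{\theta_0\mu}{\sqrt{AB}}+\text{an affine function},\\
\Pi_\eta(S)&=\frac{R_0(S)+2x(p(1)+q(1)x)-\mu}S-\frac1\gamma\int_0^1\Big(2D\chi+\varrho\,h(D/\varrho)\Big)\xi\,d\xi ,
\end{align*}
with $\chi$ and $\varrho$ evaluated at $S\xi^2$. For $A>0.9$ the inequality \eqref{eq:Psi} holds for every Lipschitz $F$. It is an equality for $(A,B)=(A_0,B_0)$ and $F=F^\circ$.

\emph{Step 2: $\Psi$ and its gradient vanish at $(A_0,B_0)$.} Near this point take $F=f^\circ(X,Y)-\chi(s)$. Both sides of \eqref{eq:Psi} are then $C^1$ and they touch at $(A_0,B_0)$, so it is enough to consider the left side. By \eqref{eq:L} we must show that
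\[
\int_{\triangle(A,B)}\big(\Phi(\hat u)-Z+\nabla\hat u\cdot\nabla\Xi-2\Xi\big)+\Theta\,\Xi(0)-\gamma\mu(\Theta-\theta_0)
\]
vanishes to first order. At $(A_0,B_0)$ its value is zero, by Green's formula and $\av{\Phi(u^\circ)}=Z$. The equations and boundary conditions of $u^\circ$ and $\varphi$ say that the expression is stationary under Lipschitz variations of $\hat u$ and $\Xi$. Hence only the motion of the boundary contributes to its derivative.

If $\Theta$ varies with $A$ fixed, the derivative is zero by the definition of $\mu$. For dilations, let $\Omega=\Phi(u^\circ)-Z+\nabla u^\circ\cdot\nabla\varphi-2\varphi$. The vector field
\[
z\,\Omega-(z\cdot\nabla u^\circ)\nabla\varphi-(z\cdot\nabla\varphi)\nabla u^\circ
\]
has divergence $2(\Phi(u^\circ)-Z-2\varphi)$, whose integral over the triangle is zero. Its outward flux is the integral of $\sqrt{A_0}\,\Omega$ over the far side, and this is the derivative under dilations.

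\emph{Step 3: convexity.} Write $\cD[\,\cdot\,]$ for the difference between a function of $(A,B)$ and its tangent plane at $(A_0,B_0)$. By Step 2, $\Psi=\cD[\Psi]$. Put
\[
\delta=A-A_0,\qquad\tau=B-A/3,\qquad S_0=A_0+B_0w ,
\]
so that $S-S_0=\delta(1+w/3)+\tau w$. Note that $A/S\ge(1+2w/3)^{-1}$. We multiply by $A$ and treat the four terms of $\Psi$ separately.

(i) By Lemma \ref{lem:Pi}, $S^3\Pi_\eta''(S)\ge\lambda(S):=0.696-2.11x$. In Taylor's formula the weight $|S-t|t^{-3}$ on the interval between $S_0$ and $S$ has mass $(S-S_0)^2/(2SS_0^2)$ and barycenter at most $(2S_0+S)/3$. Hence
\begin{gather*}
\cD[\Pi_\eta]\ge\lambda\Big(\frac{2S_0+S}3\Big)\frac{(S-S_0)^2}{2SS_0^2},\\
\lambda\Big(\frac{2S_0+S}3\Big)\ge0.65-0.426w+\frac{2.11}3\Big(\frac54-S\Big).
\end{gather*}
If $S<0.9$, then $S_0(0.9-S)\le0.9(S_0-S)$. The last term of \eqref{eq:Psi} then costs at most $0.26\cdot0.81$ in the factor $\lambda$, which is less than $2.11\cdot0.35/3$. So these two terms together contribute at least
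\[
\frac1{2A_0^2}\int_0^1\frac{0.65-0.426w}{1+2w/3}\Big(\delta+\frac{\tau w}{1+w/3}\Big)^2d\eta\ \ge\ 0.268\,\delta^2+0.1041\,\delta\tau+0.0203\,\tau^2 .
\]
The three coefficients of this elementary integral are $0.26868$, $0.10410$ and $0.02040$.

(ii) We have $\cD[B/S]=-A_0\tau(S-S_0)/(SS_0^2)$. The second term contributes
\[
2\iota_1\delta\tau+2A_0\iota_2\tau^2,\qquad\iota_1=\int_0^1\frac{Ab}{SS_0}\,d\eta,\qquad\iota_2=\int_0^1\frac{Abw}{SS_0^2}\,d\eta .
\]
By Lemma \ref{lem:norms}(d), $0\le\iota_1\le0.02$ and $2A_0\iota_2\ge0.003$.

(iii) Since $g_X$ is affine in $(A,B)$, Lemma \ref{lem:norms}(c) gives
\begin{align*}
A\,\cD\big[\|g_X\|_2^2/A\big]&=\Big\|g_X-\frac A{A_0}g_X^\circ\Big\|_2^2=\|\delta T+\tau H_X\|_2^2\\
&\le0.138\,\delta^2+0.0733\,\delta\tau+0.0184\,\tau^2 .
\end{align*}

(iv) Let $t=B/B_0\le1.654$. Minimizing over $A$ gives
\[
\cD[\theta_0/\sqrt{AB}]\ge\tfrac32t^{-1/3}+\tfrac t2-2\ge0.222\,(t-1)^2 .
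\]
By \eqref{eq:mu}, the fourth term contributes at least $0.012(B-B_0)^2=0.012(\tau+\delta/3)^2$.

Adding up, $A$ times the right side of \eqref{eq:Psi} is at least
\[
0.13\,\delta^2+(0.0388+2\iota_1)\,\delta\tau+0.0169\,\tau^2 .
\]
This form is positive definite, because $0.0788^2<0.0063$ and $4\cdot0.13\cdot0.0169>0.0087$.
\end{proof}

\subsection{The remaining edges}

The local minima of $S$ on the boundary of a cell are the feet that lie in the interior of edges. The boundary therefore splits into \emph{runs}, along which $S$ increases from a local minimum to a local maximum. A run consists of a half-edge followed by $k\ge0$ whole edges. By convexity of the cell, $y$ jumps downwards at each vertex inside a run. So the parameter $A=S/(1+y^2)$ of the successive edges increases. If $A$ is the parameter of the initial half-edge, then $y\le\sqrt{S/A-1}$ along the whole run.

\begin{prop}\label{prop:run}
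Every run satisfies $\int(\cL-\mu)\,d\theta\ge-(1+2k)\theta_0\mu$. Equality is possible only if the run is the far side of a copy of $\triangle(A_0,B_0)$.
\end{prop}

\begin{proof}
On a half-line that starts at its foot and has parameter $A$, we have $|d\theta|=dS/(2Sy)$ with $y=\sqrt{S/A-1}$. Let
\[
\cN(A)=\int(V-\mu)_-\,d\theta,\qquad\cM(A)=\int Wy^2\,d\theta=\int\frac{Wy}{2S}\,dS .
\]
By Lemma \ref{lem:V}, $(V-\mu)_-$ vanishes outside $[0.8,1.25]$ and is at most $\mu+0.0015-x^2/8$ there. This range of $S$ subtends an angle of at most $\arccos0.8<0.6436$. For $A=\frac34$ the angle is less than $0.4321$, and $\frac18\int x^2d\theta>0.00093$ over it. For $A\le0.8$ the density $1/(2Sy)$ increases with $A$. Therefore
\begin{equation}\label{eq:N}
\cN(A)\le
\begin{cases}
0.6436(\mu+0.0015)<2\theta_0\mu&\text{for all }A,\\
0.6436(\mu+0.0015)-0.00093&\text{for }\frac34\le A\le0.8,\\
\theta_0\mu-0.00088&\text{for }A\le\frac34 .
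\end{cases}
\end{equation}
The function $\cM$ is nonincreasing. The bound $W\le(1-1.5x)^2/64$ of Lemma \ref{lem:norms} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:M}
\cM(A)\le0.00444\sqrt{0.923/A-1}\quad(A\le\tfrac34),\qquad\cM(0.8)\le0.0016 .
\end{equation}
In particular $\cM(\frac34)\le0.00214$.

\emph{Runs with $A\ge\frac34$.} The initial half-edge contributes at least $-\theta_0\mu$. This follows from Proposition \ref{prop:tri}, together with $\cL\ge V>\mu$ for $S>\frac54$. A whole edge of the run has parameter $A'\ge\frac34$. By \eqref{eq:VW}, \eqref{eq:N}, \eqref{eq:M} and \eqref{eq:mu}, it contributes at least
\[
-\cN(A')-\cM(A')\ge-0.6436\mu-0.00257>-2\theta_0\mu .
\]

\emph{Runs with $A<\frac34$.} Now \eqref{eq:VW} holds on all rays. If the run ends at some $S\le\frac34$, the integrand is positive. Assume next that it reaches $S=0.8$.

Since $y\le\sqrt{S/A-1}$, the integral of $Wy^2$ over the run is at most $\cM(A)$. For the same reason, the integral of $V-\mu\ge0$ over $S\le0.8$ is at least its value $\mathcal B(A)$ on the half-line with parameter $A$. By \eqref{eq:N}, the integral of $(V-\mu)_-$ over the run is at most $(1+2k)\theta_0\mu-0.00088$. So it is enough to prove that
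\begin{equation}\label{eq:gain}
\mathcal B(A)+0.00088>\cM(A),\qquad0.01\le A\le\tfrac34 .
\end{equation}

Let $A=0.8\cos^2\alpha$ and let $\omega$ be as in Lemma \ref{lem:V}. Then $\mathcal B(A)\ge\int\omega\,d\theta\ge0.007\alpha-0.00032$, because $\int(0.007-\omega)\,d\theta$ is largest for $A=\frac34$. The bound \eqref{eq:M} is a convex function of $\alpha$. Hence for $\frac14\le A\le\frac34$ it suffices to check the endpoints, where we find $0.00232>0.00214$ and $0.00740>0.00729$.

For $0.01\le A\le\frac14$ write $A=0.3\cos^2\alpha'$, so that $0.42\le\alpha'\le1.39$. Then $\mathcal B(A)\ge0.06\alpha'$ and $\cM(A)\le0.0078\sec\alpha'$. The endpoints give $0.025>0.009$ and $0.083>0.044$. This proves \eqref{eq:gain}.

Finally, suppose that the run ends between $S=\frac34$ and $S=0.8$. Then we lose at most $0.007\arccos\sqrt{15/16}<0.0018$ in the lower bounds used for $\mathcal B(A)$. But $(V-\mu)_-$ vanishes on the run, which saves $\theta_0\mu-0.00088>0.0025$.
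\end{proof}

\subsection{Conclusion}

By Euler's formula, the cells have at most $6|\mathcal P|$ edges in total. Each of these is a whole edge or a union of two half-edges. So the numbers $1+2k$, taken over all runs, add up to at most $12|\mathcal P|$. Lemma \ref{lem:green} and Proposition \ref{prop:run} give
\[
\int_{\mathbb T}(\Phi(u)-Z)\ge\gamma\mu\,(2\pi-12\theta_0)\,|\mathcal P|=0,
\]
which is \eqref{eq:goal}. If equality holds, then $|\mathcal P|=N$ and every cell is a regular hexagon of area $\pi$ centered at its point. The points then form a copy of $\Lambda$. Conversely, $u^\circ$ gives equality. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec5}

We compare two sequences of surfaces, each carrying a linear space of sections $\psi$.
\begin{itemize}
\item The sphere of area $\pi N$, with area element $(1+|z|^2/N)^{-2}$ and $\psi=P(z)(1+|z|^2/N)^{-N/2}$, $\deg P\le N$.
\item The torus $\C/N\Lambda$, with $\psi=f(z)e^{-|z|^2/2}$, where $f$ is entire and transforms under $N\Lambda$ as $\sigma$ does.
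\end{itemize}
For such a surface $\Sigma$ put $\mathfrak m(\Sigma)=\sup_\psi\av{\log|\psi|^2-|\psi|^2}$. For the spheres, $\mathfrak m=2\log K_N-1$ by \eqref{eq:GM}. For the tori, $\mathfrak m=2\log K_\infty-1$ by Theorem \ref{thm2}. Theorem \ref{thm1} thus follows from the next proposition, applied in both directions.

\begin{prop}
If $(\Sigma_N)$ and $(\Sigma_N')$ are the two sequences, in either order, then $\liminf\mathfrak m(\Sigma_N')\ge\limsup\mathfrak m(\Sigma_N)$.
\end{prop}

\begin{proof}
Rotations of the sphere and translations of the torus provide a chart centered at any given point. As $N\to\infty$, these charts are nearly isometric on each fixed disc, and the following properties hold uniformly in the center.
\begin{enumerate}
\item[(a)] On each fixed disc, every section satisfies $|\psi|=(1+o(1))|f|e^{-|z|^2/2}$ with $f$ entire.
\item[(b)] For each polynomial $Q$ there are sections with $|\psi|\to|Q|e^{-|z|^2/2}$ locally uniformly and $\int|\psi|^2\to\int_\C|Q|^2e^{-|z|^2}$.
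\end{enumerate}
For (b), take $P=Q$ on the sphere, and periodize $Qe^{-|z|^2/2}$ on the torus.

Fix $t<\limsup\mathfrak m(\Sigma_N)$ and a small $\varepsilon>0$. Note that $t<-1$. Constants $C$ below depend only on $t$. Let $\mathbb D_L$ be the disc of radius $L$ and $L'=(1+\varepsilon)L$.

\emph{Extracting local pieces.} Take $N$ large and a section on $\Sigma_N$ whose value exceeds $t$ by a fixed amount. Averaging over the center of the chart and using (a), we find an entire function $f$ with
\[
\int_{\mathbb D_L}\log(|f|^2e^{-|z|^2})-(1+\varepsilon)^{-2}\int_{\mathbb D_{L'}}|f|^2e^{-|z|^2}\ge t\,|\mathbb D_L| .
\]
Since $\log r\le r/2$, the second integral is at most $C|\mathbb D_L|$.

Let $Q_L$ be the Taylor polynomial of $f$ of degree $\lfloor(1+\varepsilon)L^2\rfloor$. Monomials are orthogonal on discs. The fraction of the mass of $|z^k|^2e^{-|z|^2}$ that lies in $\mathbb D_L$ is $\pi_k(L)=\frac1{k!}\int_0^{L^2}r^ke^{-r}dr$. As $L\to\infty$, we have $\pi_k(L')\to1$ uniformly for $k\le(1+\varepsilon)L^2$. The ratio $\pi_k(L)/\pi_k(L')$ decreases in $k$, so it tends to zero uniformly for the remaining $k$. Hence
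\[
\int_\C|Q_L|^2e^{-|z|^2}\le(1+o(1))\int_{\mathbb D_{L'}}|f|^2e^{-|z|^2},\qquad\int_{\mathbb D_L}|f-Q_L|^2e^{-|z|^2}=o(L^2).
\]
Using $\log(r+r')\le\log\max(r,\sqrt\varepsilon)+r'/\sqrt\varepsilon$, we obtain for all $L\ge L(\varepsilon)$
\begin{equation}\label{eq:piece}
\int_{\mathbb D_L}\log\max\big(|Q_L|^2e^{-|z|^2},\varepsilon\big)-\int_\C|Q_L|^2e^{-|z|^2}\ge(t-C\varepsilon)|\mathbb D_L| .
\end{equation}

\emph{Gluing them.} By Vitali's theorem, a large square can be filled up to a fraction $\varepsilon/2$ of its area by finitely many disjoint closed discs of radii at least $L(\varepsilon)$. For large $N$ we can therefore fill $\Sigma_N'$, up to a fraction $\varepsilon$, by disjoint discs whose radii belong to a fixed finite set.

At the center of each disc of radius $L$, place the section given by (b) for $Q_L$. At each point of a maximal $1$-separated set, place the section given by (b) for the constant $2\sqrt\varepsilon$. Call all these sections $\psi_i$. Those of the second kind have total mass at most $C\varepsilon|\Sigma_N'|$, and they ensure that $\max_i|\psi_i|^2\ge\varepsilon$ everywhere.

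Let $\psi=\sum e^{i\vartheta_i}\psi_i$ with independent uniform phases $\vartheta_i$. Then $\mathbb E|\psi|^2=\sum|\psi_i|^2$. Jensen's formula, applied to one phase at a time, gives $\mathbb E\log|\psi|\ge\max_i\log|\psi_i|$ at every point. By \eqref{eq:piece},
\[
\mathfrak m(\Sigma_N')\ge\mathbb E\,\av{\log|\psi|^2-|\psi|^2}\ge t-C\varepsilon\log(1/\varepsilon)-o(1).
\]
Letting $N\to\infty$ and then $\varepsilon\to0$ proves the proposition.
\end{proof}

\section{Open problems}\label{sec6}

The argument of Section \ref{sec5} gives no useful rate of convergence.

\begin{prob}
Is $K_N<K_\infty$ for all $N$? What is the order of $K_\infty-K_N$?
\end{prob}

The construction of Sections \ref{sec2} and \ref{sec3} has analogues for other exponents, but our numerical estimates are specific to the exponent $2$.

\begin{prob}
Does $\Lambda$ minimize $\av{e^{t(u-\av u)}}$ among the solutions of \eqref{eq:pde} for every $t>0$? In the limit $t\to\infty$ this would give $\max u-\av u\ge\frac14\log3$.
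\end{prob}

By \cite{BS,O1}, the same lattice governs the linear term of the minimal logarithmic energy on the sphere. Theorem \ref{thm1} thus supports the observation of \cite{B}, although it gives no algorithm for Smale's problem.

\section{Auxiliary lemmas}\label{sec7}

Let $\epsilon_\lambda=1$ for $\lambda\in2\Lambda$ and $\epsilon_\lambda=-1$ for the other $\lambda\in\Lambda$. The Fourier expansion of $|\vartheta_1|^2$ gives
\[
\rho^\circ=\sum_{\lambda\in\Lambda}\epsilon_\lambda e^{-|\lambda|^2/2}e^{\bar\lambda z-\lambda\bar z},\qquad
\varphi=-\sum_{\lambda\ne0}\frac{\epsilon_\lambda e^{-|\lambda|^2/2}}{2|\lambda|^2}e^{\bar\lambda z-\lambda\bar z}.
\]
The first five shells of $\Lambda$ give $c^\circ=3.770919$ and the following values at the vertices of $\triangle(A_0,B_0)$.
\[
\begin{array}{c|ccc}
z&0&\sqrt{A_0}&\sqrt{A_0}+i\sqrt{B_0}\\\hline
u^\circ&-\infty&0.145956&0.189560\\
\varphi&0.135877&-0.045487&-0.066147\\
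g^\circ&-0.015445&-0.031404&0.024506
\end{array}
\]

\begin{lem}\label{lem:model}
On $\triangle(A_0,B_0)$, with $r=|z|$ and $s=r^2$, we have $g^\circ=g^\circ(0)+g_*+E$, where
\[
g_*=0.0012\,s^2-(0.0278-0.0051\,s)\Re z^6,\qquad|\nabla E|\le0.002\,r+0.0017\,r^{11}.
\]
Moreover $|F^\circ|\le0.028$, and $|F^\circ|\le0.014$ on the part of the hypotenuse where $s\le0.9$.
\end{lem}

\begin{proof}
We have $\log(\sigma/z)=-\sum_{k\ge1}G_{6k}z^{6k}/(6k)$. The Eisenstein series satisfy $\ell^6G_6=5.86303$, $\ell^{12}G_{12}=6.00964$ and $\ell^{6k}|G_{6k}|\le6.1$. Put $a_6=G_6/6=0.0204698$. For $s\le S_c$ it follows that
\begin{equation}\label{eq:f}
f^\circ=-0.002038-a_6\Re z^6+f_1,\qquad|f_1|\le0.00071,\qquad|\nabla f_1|\le0.00274\,r^{11}.
\end{equation}
The bounds for $F^\circ=f^\circ-\chi$ follow from \eqref{eq:f}. Indeed $-s^3\le\Re z^6\le A_0^3$, $-0.0027\le\chi\le0.007$, and $a_6s^3-\chi(s)$ is increasing on $[0,S_c]$.

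Next, $\sigma/z=1-a_6z^6+\sigma_1$, where the moduli of the terms of $\sigma_1$ add up to at most $1.1\cdot10^{-5}r^{12}$. We integrate $\Delta\varphi=2(c^\circ se^{-s}|\sigma/z|^2-1)$ term by term in $z$ and $\bar z$. The harmonic terms of $\varphi$ are $d_k\Re z^k$ with $6\mid k$, where
\[
d_k=-\sum_{\lambda\ne0}\frac{\epsilon_\lambda e^{-|\lambda|^2/2}\bar\lambda^k}{|\lambda|^2k!},\qquad d_6=0.0123491,\qquad d_{12}=3.4\cdot10^{-6}.
\]
This gives
\begin{gather*}
\varphi=\varphi(0)-\frac s2+c^\circ I(s)+\big(d_6-2a_6c^\circ J(s)\big)\Re z^6+\varphi_1,\\
J(s)=\sum_{k\ge0}\frac{(-1)^ks^{k+2}}{2\,k!\,(k+2)(k+8)} .
\end{gather*}
The remainder $\varphi_1$ comes from the $d_k$ with $k\ge12$, from $a_6^2s^6$, and from $\sigma_1$. These contribute at most $0.00005\,r^{11}$, $0.00011\,r^{11}$ and $0.00005\,r^{11}$ to its gradient. So $f_1/2-\varphi_1/(2\gamma)$ has gradient at most $0.0017\,r^{11}$.

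Up to a constant, the rest of $E$ is $E_1(s)-E_2(s)\Re z^6$, where
\begin{align*}
E_1'(s)&=\frac{m(s)+s-c^\circ(1-(1+s)e^{-s})}{4\gamma s}-0.0024\,s,\\
E_2(s)&=0.0262535-0.200253\,J(s)-0.0278+0.0051\,s .
\end{align*}
On $[0,S_c]$ these explicit functions satisfy
\[
|E_1'|\le0.00065,\qquad s^2\max\big(6|E_2|,\,|6E_2+2sE_2'|\big)\le0.0007 .
\]
The extreme values of $E_1'$ are about $0.00060$, near $s=0.5$, and $-0.00053$, near $s=1.12$. The maximum of the second expression is about $0.00051$, at $s=S_c$. Together the two terms contribute at most $0.002\,r$ to $|\nabla E|$.
\end{proof}

A star will denote the function obtained by using $g_*$ in place of $g^\circ$. Since $\Re z^6=A_0^3\xi^6(1-5w+\frac53w^2-\frac1{27}w^3)$, we find
\begin{align*}
p_*&=0.001223\,\xi^4+0.000788\,\xi^6-0.000970\,\xi^8,\\
q_*&=0.002539\,\xi^4+0.231186\,\xi^6-0.047480\,\xi^8,\\
T_*&=0.005803\,\xi^3+1.524303\,\xi^5-0.410272\,\xi^7,\\
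\partial_XH_*&=0.004353\,w\xi^3+(1.371875\,w-0.228646\,w^2)\xi^5\\
&\qquad-(0.319542\,w-0.011835\,w^3)\xi^7,\\
b_*&=w(1-w)(0.10564-0.00832\,w+0.00014\,w^2).
\end{align*}
By Lemma \ref{lem:model}, $|\partial_\xi E|$ is at most $0.00182\,\xi+0.00095\,\xi^{11}$ on the side $Y=0$, and at most $0.00242\,\xi+0.00532\,\xi^{11}$ on the hypotenuse. Integrating polynomials, we obtain the table below, in which $x_c=S_c-1$. Its last row bounds the $\|\cdot\|_2$ distance between each function and its starred version.
\[
\begin{array}{c|ccccc}
&p'&q'&p'+x_cq'&T&H_X\\\hline
\text{starred norm}&0.0013&0.3103&0.06608&\sqrt{0.11618}&\sqrt{0.01496}\\
\text{error}&0.0015&0.0113&0.0023&0.0125&0.0103
\end{array}
\]
In addition $\iint T_*\,\partial_XH_*\,dX\,dY=0.03185$.

\begin{lem}\label{lem:norms}
The following hold for $|x|\le\frac14$ and all real $\delta,\tau$.
\begin{enumerate}
\item[(a)] $\|p'+xq'\|_2\le0.003+0.322|x|$.
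\item[(b)] $W(S)\le(1-1.5x)^2/64$.
\item[(c)] $\|\delta T+\tau H_X\|_2^2\le0.138\,\delta^2+0.0733\,\delta\tau+0.0184\,\tau^2$.
\item[(d)] $b\ge-0.0005$. In Proposition \ref{prop:tri}, $0\le\iota_1\le0.02$ and $\iota_2\ge0.0017$.
\item[(e)] The function $G$ of Section \ref{sec3} satisfies $G\le0.043$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is read from the table.

(b) We have $W_*=0.012242-0.043912x+0.039403x^2$, and the error bounds give
\[
\sqrt W\le\sqrt{W_*}+0.0077S+0.0015+0.0113|x| .
\]
The right side is convex in $x$. It is less than $0.171$ at $x=-\frac14$ and less than $0.076$ at $x=\frac14$.

(c) Use the table together with $(t_1+t_2)^2\le1.15\,t_1^2+\frac{23}3t_2^2$ and
\[
(0.0125|\delta|+0.0103|\tau|)^2\le3.5\,(0.0125\,\delta)^2+1.4\,(0.0103\,\tau)^2 .
\]

(d) On the far side $|\partial_\eta E|\le0.0128B_0$. Hence $|b-b_*|\le0.0128\,\eta(1-\eta)(1+2\eta)$. Since $b_*\ge0.097w(1-w)$, we get $b\ge0$ for $\eta\ge0.15$ and $b\ge-0.0005$ everywhere. We have $\int b_*\,d\eta=0.01361$ and $\int b_*w\,d\eta=0.00578$. The corresponding integrals of the error bound are $0.00427$ and $0.00150$. Now use $0.6\le A/S\le1$ and $A_0\le S_0\le S_c$.

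(e) Since $\chi\ge-0.0027$, it is enough to show that $g\le0.04$ on rays with $\frac34\le S\le\frac54$. There $g$ is affine in $x$ or in $(A,B)$, so we need only consider $p\pm q/4$ and $p-q/4+H/2$. The function $g_*$ increases with $\eta$, so $0\le H_*\le q_*$. The three starred functions are thus at most $p_*+q_*/4\le0.0477$. The errors are at most $0.007$, and $g^\circ(0)<-0.0154$.
\end{proof}

\begin{lem}\label{lem:mu}
We have $0.0066\le\mu\le0.0088$.
\end{lem}

\begin{proof}
All angular derivatives vanish on the hypotenuse. By Lemma \ref{lem:ray},
\[
\mu=0.011316-\|p'+x_cq'\|_2^2+\frac1{2\gamma}\int_0^{S_c}\varrho\beta(F^\circ)\,ds+\int_0^{\sqrt{S_c}}(\partial_re^\circ)^2\,r\,dr .
\]
The table shows that the first two terms add up to a number in $[0.00663,0.00725]$. The other two are nonnegative. By Lemma \ref{lem:model} and $\beta(F^\circ)\le2.04(F^\circ)^2$, the third is at most
\[
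2.04\,(0.8615\cdot0.014^2+0.4284\cdot0.028^2)/(2\gamma)<0.0014 .
\]
On the hypotenuse, the $\xi$-derivatives of $-a_6\Re z^6-g_*$, $E$ and $f_1$ have norms at most $0.0049$, $0.0023$ and $0.0018$. So the fourth term is less than $0.0001$.
\end{proof}

\begin{lem}\label{lem:V}
Let $\omega(S)=\min(0.007,\ 0.002+0.12(0.8-S))$.
\begin{enumerate}
\item[(a)] $R-\frac{3n}{8\gamma}\ge R_0-0.13(0.9-S)^2$ on $[\frac34,0.9]$.
\item[(b)] $V\ge-0.0015+x^2/8$ on $[0.8,\frac54]$, and $V>\mu$ on $[\frac54,\infty)$.
\item[(c)] $V-\mu\ge\omega$ on $(0,0.8]$, and $V-\mu\ge0.06$ on $(0,0.3]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $d=0.9-S\le0.15$. Since $n''=\varrho'$ is decreasing, comparison with $S=\frac34$ gives $n\le0.1225d^2$ and $|n'|\le0.294d$. Differentiation gives
\[
\gamma(R''-R_0'')=-\frac{xn'}S-\frac{(1+S)n}{2S^2}.
\]
So $|R''-R_0''|\le0.33d$ and $|R-R_0|\le0.0083d^2$. Finally, $\frac38\cdot0.1225/\gamma<0.12$.

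(b) For $|x|\le\frac14$, part (a) and Lemma \ref{lem:norms}(a) give
\begin{equation}\label{eq:Vlow}
V\ge-0.00142-0.00366x-0.00194|x|+0.2662x^2+j(S)-0.13(0.9-S)_+^2 .
\end{equation}
We use $j\ge-x^3/3$. For $x\le0$ the first claim follows from $|x|^3/3\ge0.13(|x|-0.1)_+^2$. For $x\ge0$ it reduces to $0.00008-0.0056x+(0.1412-x/3)x^2\ge0$, which is checked separately on $[0,0.1]$ and $[0.1,0.25]$ by bounding $x/3$.

Since $j(\frac54)=-0.004518$, \eqref{eq:Vlow} gives $V(\frac54)>0.0092>\mu$. For $S>\frac54$ we have $V'=0.0193+2(g_{5/4}-\chi)|_{s=5/4}=0.0193+2\cdot0.0213>0$.

(c) On $[\frac34,0.8]$, \eqref{eq:Vlow} gives $V\ge0.0109+0.12(0.8-S)$, which suffices. For $S\le\frac34$ write $V=R_1+R_2$, where
\[
R_1=R-\frac n{4\gamma},\qquad R_2=\frac{2m(S)}\gamma\,g_{3/4}(\sqrt S)-\int_0^{\sqrt S}(g_{3/4}')^2\,r\,dr .
\]
With $\bar\varrho=S^{-1}\int_0^S\varrho$ we have
\[
2\gamma SR_1''=\tfrac32(1-S)\varrho+3S-1-(1+S)\bar\varrho .
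\]
This expression increases on $[0,0.3]$, where $((1-S)\varrho)'\ge0$, $\bar\varrho\le0.47$ and $\bar\varrho'\le1.9$. It is positive on $[0.3,\frac34]$, where $\bar\varrho\le\frac23\varrho$ and $0.84\le\varrho\le1.342$. Also $R_1'(\frac34)=-0.0237$. Hence $R_1$ first increases and then decreases, and its minimum on any interval is attained at an endpoint. Its values are
\[
R_1(0)=0.07365,\quad R_1(0.3)=0.07485,\quad R_1(0.5)=0.01986,\quad R_1(\tfrac34)=-0.00325 .
\]

Let $t=4S/3$. The formula for $p_*-q_*/4$ and the error bounds show that $g_{3/4}\le0$. For $\frac23\le t\le1$ they give
\[
g_{3/4}(\sqrt S)\le-0.013-0.045t^3,\qquad\int_0^{\sqrt S}(g_{3/4}')^2\,r\,dr\le(0.0765t^2+0.003t)^2\le0.0064t^3 .
\]
On the same range $-m/\gamma\ge0.742-0.5t$, by concavity. Therefore $R_2\ge-0.0019$ for $S\le\frac12$, while for $\frac12\le S\le\frac34$
\[
R_2\ge2(0.013+0.045t^3)(0.742-0.5t)-0.0064t^3\ge0.0196 .
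\]
Thus $V\ge0.07$ on $(0,0.3]$ and $V\ge0.016$ on $(0,\frac34]$. Now apply Lemma \ref{lem:mu}.
\end{proof}

\begin{lem}\label{lem:Pi}
For $0\le\eta\le1$ and $\frac34\le S\le\frac54$, the function $\Pi_\eta$ is $C^1$, and $S^3\Pi_\eta''(S)\ge0.696-2.11x$ almost everywhere.
\end{lem}

\begin{proof}
The first term of $\Pi_\eta$ contributes to $S^3\Pi_\eta''$ exactly
\[
2\big(k_0-k_1-2p(1)+2q(1)-\mu\big)-x-\log S\ \ge\ 0.7267-x-\log S .
\]
By Lemma \ref{lem:model}, $|D|\le0.058\,\varrho(S_0\xi^2)$, where $S_0=A_0+B_0w$. In particular $2|D|/\gamma\le0.42$.

The function $\chi$ vanishes for $s<0.9$. Its derivative jumps by $-\frac1{18}$ at $s=0.9$, and $\chi''=1/(2s^2)$ afterwards. So the term containing $\chi$ contributes nothing for $S<0.9$, and at least $-0.42\,(0.0225+(S-0.9)/4)$ for $S>0.9$.

For the last term let $t=D/\varrho$, with $\varrho=\varrho(S\xi^2)$. Since $\varrho(s)$ is nondecreasing and $\varrho(s)/s$ is decreasing, we have $|t|\le0.094$ and $S\varrho t^2\le1.25\cdot0.058^2(1+\gamma)$. Where $s=S\xi^2<0.9$,
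\[
\partial_S^2\big(\varrho\,h(t)\big)=\frac\varrho{S^2}\Big(\frac{t^2(1-s)^2}{1+t}+\big(t-\log(1+t)\big)s(2-s)\Big)\le\frac{1.11\,\varrho t^2}{S^2}.
\]
This contributes at least $-0.0085$. The jump of $\varrho'$ at $s=0.9$, of size $0.154$, contributes at least $-0.0005$.

Adding these bounds and using $\log S\le x-x_-^2/2$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBEM} B. Beauzamy, E. Bombieri, P. Enflo and H. L. Montgomery, \emph{Products of polynomials in many variables}, J. Number Theory 36 (1990), 219--245.

\bibitem{B} C. Beltr\'an, \emph{The state of the art in Smale's 7th problem}, in Foundations of Computational Mathematics, Budapest 2011, Cambridge University Press.

\bibitem{BEMO} C. Beltr\'an, U. Etayo, J. Marzo and J. Ortega-Cerd\`a, \emph{A sequence of polynomials with optimal condition number}, J. Amer. Math. Soc. 34 (2021), 219--244.

\bibitem{BS} L. B\'etermin and E. Sandier, \emph{Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere}, Constr. Approx. 47 (2018), 39--74.

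\bibitem{C} Q. Cheng, \emph{The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability}, arXiv:2612.12459.

\bibitem{DS} G. Di Fratta and V. V. Slastikov, \emph{The triangular Abrikosov constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein condensates}, arXiv:2611.17543.

\bibitem{E} U. Etayo, \emph{A sharp Bombieri inequality, logarithmic energy and well conditioned polynomials}, arXiv:1912.05521.

\bibitem{EHO} U. Etayo, H. Hedenmalm and J. Ortega-Cerd\`a, \emph{A Bombieri-type inequality and equidistribution of points}, preprint.

\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.

\bibitem{H} H. Hedenmalm, \emph{Bloch functions, asymptotic variance, and geometric zero packing}, Amer. J. Math. 142 (2020), 267--321.

\bibitem{HX} H. Hedenmalm and S.-Y. Xie, \emph{Exponential Green energies, quantization, and minimizers on compact Riemann surfaces}, arXiv:2610.15004.

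\bibitem{MS} C. B. Muratov and T. M. Simon, \emph{Rigidity of the Abrikosov lattice}, arXiv:2612.10083.

\bibitem{O1} OpenAI, \emph{Triangular minimality for planar Coulomb renormalized energy}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Universal optimality of the triangular lattice}, preprint, 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
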